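\documentclass[11pt]{article}
\usepackage{amsthm, amsmath, amssymb, enumitem, times, hyperref}
\usepackage[margin=1in]{geometry}

\def\bE{\mathbb{E}}
\def\bP{\mathbb{P}}
\def\bR{\mathbb{R}}
\DeclareMathOperator\Cov{\mathrm{Cov}}
\DeclareMathOperator\Var{\mathrm{Var}}
\def\KS{\mathrm{KS}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Reconstruction Threshold for the Ising Model on Graphs with Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the reconstruction problem for the ferromagnetic Ising model on general graphs. Evans, Kenyon, Peres and Schulman \cite{EKPS00} showed that on a tree the information which a set of spins carries about another spin is at most the sum of the individual informations, and asked whether this remains true on graphs with cycles. We prove that it holds on every graph. The proof treats the model as a single multi-terminal channel in the sense of \cite{GP23}, and bounds the contribution of each terminal using a correlation inequality of \cite{DSS23}. It follows that on any infinite graph the free Gibbs measure is extremal as soon as the two-point function is square summable.

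We then locate the reconstruction threshold on every Cayley graph of a non-elementary hyperbolic group and on every regular tiling of the hyperbolic plane. It is the Kesten-Stigum (KS) threshold, at which the sum of squared correlations over a ball starts to grow exponentially. Below it the free measure is extremal, and above it a linear estimator succeeds. We also show that this threshold is strictly larger than the uniqueness threshold. To our knowledge, these are the first sharp results on this problem for one-ended nonamenable graphs. We do not decide what happens exactly at the threshold.
\end{abstract}

\section{Introduction} \label{sec:intro}
\paragraph{Ising model.}
Let $G=(V,E)$ be a finite graph with couplings $J_e\ge 0$ and an external field $g\in\bR^V$. The ferromagnetic Ising model is the distribution
\begin{align}
  \mu(\sigma)\propto \exp\Big(\sum_{xy\in E}J_{xy}\sigma_x\sigma_y+\sum_{x\in V}g_x\sigma_x\Big),\qquad \sigma\in\{\pm\}^V.
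\end{align}
Throughout the paper, $\tau(x,y)$ denotes the correlation $\bE[\sigma_x\sigma_y]$ computed at \emph{zero} field.

Now let $G$ be infinite, connected and locally finite, with a root $o$. Write $S_r(x)$ and $\Lambda_r(x)$ for the sphere and the ball of radius $r$ around $x$, and omit $x$ when $x=o$. At zero field the Ising models on $\Lambda_r$ converge to a Gibbs measure, called the free measure. When all couplings equal $\beta>0$ we denote it by $\mu_\beta$, and its correlations by $\tau_\beta$. We say reconstruction is possible if
\begin{align}
  \lim_{r\to\infty}I(\sigma_o;\sigma_{V\setminus\Lambda_r})>0.
\end{align}
A Gibbs measure is extremal if and only if its tail $\sigma$-algebra is trivial, so extremality rules out reconstruction. Uniqueness of the Gibbs measure, which holds below a critical value $\beta_c$ and fails above it, is a stronger property than extremality of $\mu_\beta$.

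\paragraph{Reconstruction on trees.}
On the tree in which every vertex has $k$ children, $\beta_c$ is given by $k\tanh\beta=1$. The free measure stays extremal up to the Kesten-Stigum threshold $k\tanh^2\beta=1$ \cite{KS66,BRZ95,Iof96}. General trees were treated in \cite{EKPS00,PP10}. The impossibility proof of \cite{EKPS00} rests on the inequality
\begin{align} \label{eqn:ekps}
  I(\sigma_o;\sigma_W)\le\sum_{w\in W}I(\sigma_o;\sigma_w),
\end{align}
valid at zero field for every finite set $W$ of vertices of a tree. It is not a formal property of mutual information, because the spins in $W$ are dependent given $\sigma_o$.

\paragraph{Graphs with cycles.}
\cite{EKPS00} asked whether \eqref{eqn:ekps} extends beyond trees (see also \cite{Per99,ABA19}). The closest progress that we know of concerns a different model, spin synchronization, in which the spins are independent and the edges are observed through noisy channels. For that model \cite{AB20,PW20} proved percolation bounds on all graphs, and \cite{ABA19} proved a subadditivity inequality on series-parallel graphs.

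The Ising model itself has a rich phase diagram on nonamenable graphs (see \cite{Lyo00} for a survey). On the hyperbolic plane, \cite{SS90} constructed uncountably many mutually singular Gibbs measures at low temperature. For planar hyperbolic graphs and for highly nonamenable graphs, \cite{Wu00,Sch01,HJL02} found an interval above $\beta_c$ on which $\mu_\beta$ is not the average of the plus and minus measures. This does not show that $\mu_\beta$ is extremal there. The proofs of extremality on trees use the conditional independence of subtrees, which has no counterpart on a hyperbolic tiling. To our knowledge, it was not even known that the set of $\beta$ for which $\mu_\beta$ is extremal on such a tiling is an interval.

\paragraph{Multi-terminal SDPI.}
Our starting point is the multi-terminal strong data processing inequality (SDPI), which \cite{GP23} introduced for broadcasting on hypertrees. A hyperedge is regarded as one channel $B$ from a parent spin to a family of child spins $(\sigma_w)_{w\in W}$, called terminals. Each terminal is observed through its own channel $P_w$. One then bounds the information carried by the combined channel $(\prod_wP_w)\circ B$ by a weighted sum of the informations carried by the $P_w$. If the weights can be taken to be the squared correlations between the parent and the terminals, then the KS threshold is tight. For the hyperedges of the hypergraph stochastic block model this happens when they are small, but KS is not tight in general once they are large \cite{GP23,GP24,Gu26}.

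We apply this idea to a graph which has no tree structure at all. The whole region enclosed by a cutset plays the role of one hyperedge, and the vertices of the cutset are its terminals. This requires a multi-terminal SDPI whose constants do not deteriorate with the number of terminals.

\paragraph{Our results.}
Our first result gives such an inequality for every ferromagnet. For $t\in[0,1]$ let
\begin{align}
  \varphi(t):=\frac{1+t}2\log(1+t)+\frac{1-t}2\log(1-t)
\end{align}
be the mutual information between two uniform signs with correlation $t$. It is increasing, and $t^2/2\le\varphi(t)\le t^2$. Binary memoryless symmetric (BMS) channels and their $\chi^2$-capacity $C_{\chi^2}$ are recalled in Section~\ref{sec:prelim}.

\begin{theorem}[Multi-terminal SDPI for ferromagnets] \label{thm:sdpi}
  Consider a ferromagnetic Ising model on a finite graph.
  \begin{enumerate}[label=(\roman*)]
    \item \label{item:sdpi-mi} For any external field and any disjoint $A,W\subseteq V$,
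    \begin{align} \label{eqn:sdpi-mi}
      I(\sigma_A;\sigma_W)\le\sum_{x\in A}\sum_{w\in W}\varphi(\tau(x,w)).
    \end{align}
    In particular, at zero field \eqref{eqn:ekps} holds on every graph.
    \item \label{item:sdpi-chi2} At zero field, let $o\notin W$ and let $B$ be the channel $\sigma_o\mapsto\sigma_W$. For any BMS channels $(P_w)_{w\in W}$,
    \begin{align} \label{eqn:sdpi-chi2}
      C_{\chi^2}\Big(\Big(\prod_{w\in W}P_w\Big)\circ B\Big)\le\sum_{w\in W}\tau(o,w)^2\,C_{\chi^2}(P_w).
    \end{align}
  \end{enumerate}
\end{theorem}

Part~\ref{item:sdpi-mi} answers the question of \cite{EKPS00}. It also carries their extremality criterion over to all graphs. A cutset is a finite set $\Pi\subseteq V\setminus\{o\}$ whose removal leaves $o$ in a finite component.

\begin{theorem}[Non-reconstruction on general graphs] \label{thm:general}
  Let $G$ be infinite, connected and locally finite, with positive couplings, and let $\tau$ be the correlation function of the free measure. If
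  \begin{align} \label{eqn:cutset}
    \inf_{\Pi\text{ cutset}}\ \sum_{w\in\Pi}\tau(o,w)^2=0,
  \end{align}
  then the free measure is extremal. More generally, for any external field, every limit point of the Ising models on the balls $\Lambda_r$ is extremal.
\end{theorem}

Condition \eqref{eqn:cutset} holds whenever $\sum_v\tau(o,v)^2<\infty$. For example, $\tau_\beta(o,v)$ is at most the sum of $(\tanh\beta)^{\text{length}}$ over the paths from $o$ to $v$ \cite{Fis67}. So $\mu_\beta$ is extremal if $\rho\tanh\beta<1$, where $\rho$ is the norm of the adjacency operator on $\ell^2(V)$.

Next we show that Theorem~\ref{thm:general} is sharp on a large class of graphs with cycles.

\begin{definition}[Hyperbolic lattice] \label{defn:lattice}
  A hyperbolic lattice is a connected, locally finite, nonamenable, Gromov hyperbolic graph on which some group $\Gamma$ of automorphisms acts vertex-transitively with finite stabilizers.
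\end{definition}

The class contains every Cayley graph of a non-elementary hyperbolic group and every regular tiling of the hyperbolic plane by compact polygons. For a hyperbolic lattice we define
\begin{align} \label{eqn:ks}
  \kappa(\beta):=\limsup_{R\to\infty}\frac1R\log\sum_{v\in\Lambda_R}\tau_\beta(o,v)^2,\qquad
  \beta_{\KS}:=\inf\{\beta:\kappa(\beta)>0\}.
\end{align}
The function $\kappa$ is non-negative and non-decreasing. On the regular tree of degree $k+1$, $\beta_{\KS}$ solves $k\tanh^2\beta=1$.

\begin{theorem}[KS is tight on hyperbolic lattices] \label{thm:hyp}
  Let $G$ be a hyperbolic lattice.
  \begin{enumerate}[label=(\roman*)]
    \item \label{item:hyp-below} If $\beta<\beta_{\KS}$, then $\mu_\beta$ is extremal and reconstruction is impossible.
    \item \label{item:hyp-above} If $\beta>\beta_{\KS}$, then reconstruction is possible. In fact there is $c>0$ such that, for every $r$, some linear combination of spins outside $\Lambda_r$ has correlation at least $c$ with $\sigma_o$.
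  \end{enumerate}
\end{theorem}

Our last result shows that part~\ref{item:hyp-below} always reaches into the non-uniqueness phase.

\begin{theorem}[Intermediate phase] \label{thm:gap}
  Every hyperbolic lattice satisfies $\beta_c<\beta_{\KS}<\infty$. Hence there is a non-empty interval of $\beta$ on which the Gibbs measure is not unique and the free measure is extremal.
\end{theorem}

\paragraph{Our technique.}
For Theorem~\ref{thm:sdpi} we reveal the terminals one at a time. The spins already revealed act as an external field of mixed sign. The inequality of \cite{DSS23}, which is the deepest input of the paper, implies that no such field can increase the effective coupling between two spins. A two-spin computation turns this into a bound on conditional information. The same inequality was used along a different revealing process by \cite{BD24} to prove log-Sobolev inequalities.

For Theorem~\ref{thm:hyp}\ref{item:hyp-below} we must pass from subexponential growth in \eqref{eqn:ks} to sums over spheres that tend to zero. We first show that these sums are bounded, by a concatenation argument which \cite{Gou14} used for Green functions. We then show that they cannot concentrate in a narrow cone. Otherwise two different concatenations, made at many possible positions, would produce too much mass. Finally we lower $\beta$ slightly, which by an argument of \cite{GP97} shrinks small correlations by a large factor.

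Theorem~\ref{thm:hyp}\ref{item:hyp-above} comes from comparing the action of $\Gamma$ on spins with its regular representation. Comparisons of this kind are known for factors of i.i.d.\ processes (e.g., \cite{BSV15}). Theorem~\ref{thm:gap} uses the cone estimate a second time, now at $\beta_c$ and for first powers of $\tau$. Its analogue for Bernoulli percolation is due to \cite{Hut19}.

\paragraph{Structure of the paper.}
Section~\ref{sec:prelim} collects the facts that we quote. Section~\ref{sec:sdpi} proves Theorems~\ref{thm:sdpi} and~\ref{thm:general}. Section~\ref{sec:hyp} proves Theorem~\ref{thm:hyp}\ref{item:hyp-below} from two estimates, and Section~\ref{sec:discussion} describes the limits of the method.

The two estimates are proved in Sections~\ref{sec:cones} and~\ref{sec:strict}. Section~\ref{sec:recon} proves Theorem~\ref{thm:hyp}\ref{item:hyp-above}, and Section~\ref{sec:gap} proves Theorem~\ref{thm:gap}.

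\section{Preliminaries} \label{sec:prelim}
Logarithms are natural. A BMS channel $P$ is equivalent to the following experiment. A variable $\theta\in[0,1]$ is drawn independently of the input and is revealed, and then the input sign is flipped with probability $(1-\theta)/2$. The $\chi^2$-capacity is $C_{\chi^2}(P)=\bE\theta^2$. Equivalently, it is the second moment of the posterior mean of a uniform input.

We use the standard correlation inequalities (see \cite{Geo11,Gri06}). By the FKG inequality, any two spins have non-negative covariance under any field. By the Griffiths inequalities, $\tau$ is non-decreasing in the couplings, and hence in the graph, and
\begin{align} \label{eqn:griffiths}
  \tau(x,z)\ge\tau(x,y)\,\tau(y,z),\qquad \tau_\beta(x,y)\ge(\tanh\beta)^{d(x,y)}.
\end{align}
On an infinite graph $\tau_\beta(x,y)$ is an increasing limit of continuous non-decreasing functions of $\beta$, so it is left-continuous.

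The next statement is the case of \cite[Theorem 1.1]{DSS23} in which the boundary is a single vertex.

\begin{lemma}[\cite{DSS23}] \label{lem:dss}
  For a ferromagnetic Ising model on a finite graph with any field $g\in\bR^V$, and distinct vertices $x,w$,
  \begin{align}
    \bE[\sigma_x\mid\sigma_w=+]-\bE[\sigma_x\mid\sigma_w=-]\le 2\tau(x,w).
  \end{align}
\end{lemma}

The Gromov product is $(x|y)_z:=\frac12(d(x,z)+d(y,z)-d(x,y))$. A graph is Gromov hyperbolic if there is $\delta\ge0$ such that
\begin{align} \label{eqn:hyperbolic}
  (x|y)_z\ge\min\{(x|u)_z,(u|y)_z\}-\delta\qquad\text{for all }x,y,z,u.
\end{align}
In Definition~\ref{defn:lattice}, the group $\Gamma$ is quasi-isometric to $G$, so it is a non-elementary hyperbolic group \cite{GH90}. For $g,h\in\Gamma$ we write $|g|:=d(o,go)$ and $(g|h):=(go|ho)_o$, so that
\begin{align}
  |g^{-1}h|=|g|+|h|-2(g|h).
\end{align}
Sums over $\Gamma$ and over $V$ differ by the factor $|\Gamma_o|$, the order of the stabilizer of $o$.

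\section{Multi-terminal SDPI} \label{sec:sdpi}
A distribution of a pair of signs $(s,t)$ with full support can be written uniquely as $p(s,t)\propto\exp(Jst+as+bt)$. We call
\begin{align}
  J=\frac14\log\frac{p(+,+)\,p(-,-)}{p(+,-)\,p(-,+)}
\end{align}
its effective coupling. It has the same sign as $\Cov(s,t)$.

\begin{lemma}[Conditioning does not increase the coupling] \label{lem:coupling}
  Consider a ferromagnetic Ising model on a finite graph with any field. Let $x\ne w$, and condition on the values of any set of other spins. The effective coupling $J$ of $(\sigma_x,\sigma_w)$ satisfies $0\le\tanh J\le\tau(x,w)$.
\end{lemma}
\begin{proof}
  The conditional law is a ferromagnetic Ising model on a subgraph, with a modified field. Passing to a subgraph only decreases $\tau$, so we may assume that there is no conditioning. The FKG inequality gives $J\ge0$.

  Write the law of $(\sigma_x,\sigma_w)$ as $\exp(Jst+as+bt)$ up to normalization, and subtract $a$ from the field at $x$. The law of the pair becomes proportional to $\exp(Jst+bt)$, so $\bE[\sigma_x\mid\sigma_w=\pm]=\pm\tanh J$. Now apply Lemma~\ref{lem:dss} to the new field.
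\end{proof}

\begin{lemma}[Symmetric pairs are extremal] \label{lem:pair}
  If $(s,t)$ has effective coupling $J\ge0$, then
  \begin{align}
    I(s;t)\le\varphi(\tanh J),\qquad \Var(\bE[s\mid t])\le\tanh^2J.
  \end{align}
\end{lemma}
\begin{proof}
  The variable $\bE[s\mid t]=\tanh(a+Jt)$ takes two values, whose difference is
  \begin{align}
    \frac{\sinh 2J}{\cosh^2a+\sinh^2J}\le2\tanh J.
  \end{align}
  This gives the second inequality.

  For the first, we keep the marginals fixed and vary the covariance. For $0\le c\le c_*:=\Cov(s,t)$ let $p_c(s,t)=p(s)p(t)+cst/4$. This is a convex combination of $p$ and the product of its marginals, so it has full support. Let $J(c)$ and $I(c)$ be its effective coupling and mutual information. Then $J(0)=I(0)=0$ and
  \begin{align}
    I'(c)=\frac14\sum_{s,t}st\log p_c(s,t)=J(c),\qquad
    J'(c)=\frac1{16}\sum_{s,t}\frac1{p_c(s,t)}.
  \end{align}
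  Put $u=\sqrt{p_c(+,+)p_c(-,-)}$ and $v=\sqrt{p_c(+,-)p_c(-,+)}$, so that $u/v=e^{2J(c)}$. By AM-GM, $\sum 1/p_c\ge 2/u+2/v$ and $1=\sum p_c\ge2u+2v$. Multiplying these,
  \begin{align}
    J'(c)\ge\frac14(u+v)\Big(\frac1u+\frac1v\Big)=\cosh^2J(c).
  \end{align}
  Therefore
  \begin{align}
    I(s;t)=\int_0^{c_*}J(c)\,dc\le\int_0^{c_*}\frac{J(c)J'(c)}{\cosh^2J(c)}\,dc
    =J\tanh J-\log\cosh J=\varphi(\tanh J).
  \end{align}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sdpi}]
  \textbf{Part \ref{item:sdpi-mi}:}
  Enumerate $A=\{x_1,x_2,\ldots\}$ and $W=\{w_1,w_2,\ldots\}$. The chain rule, applied to both arguments, gives
  \begin{align}
    I(\sigma_A;\sigma_W)=\sum_{i,j}I(\sigma_{x_i};\sigma_{w_j}\mid\sigma_{x_1},\ldots,\sigma_{x_{i-1}},\sigma_{w_1},\ldots,\sigma_{w_{j-1}}).
  \end{align}
  For every value of the conditioning spins, Lemmas~\ref{lem:coupling} and~\ref{lem:pair} bound the $(i,j)$ term by $\varphi(\tau(x_i,w_j))$. This proves \eqref{eqn:sdpi-mi}. At zero field, $\varphi(\tau(o,w))=I(\sigma_o;\sigma_w)$, which gives \eqref{eqn:ekps}. (If $o\in W$, then \eqref{eqn:ekps} is trivial.)

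  \textbf{Part \ref{item:sdpi-chi2}:}
  Suppose first that each $P_w$ is the identity. Let $m_j=\bE[\sigma_o\mid\sigma_{w_1},\ldots,\sigma_{w_j}]$. This is a martingale with $m_0=0$. By Lemmas~\ref{lem:coupling} and~\ref{lem:pair}, its $j$-th increment has conditional variance at most $\tau(o,w_j)^2$. Hence $C_{\chi^2}(B)\le\sum_w\tau(o,w)^2$.

  In general, condition on the variables $\theta_w$ of the channels $P_w$. Attach to each $w$ a new leaf $w'$ with coupling $\tanh^{-1}\theta_w$, and take $w'=w$ if $\theta_w=1$. The law of the old spins is unchanged, the spins $\sigma_{w'}$ are distributed as the channel outputs, and $\tau(o,w')=\theta_w\tau(o,w)$. Apply the first case to the terminals $w'$ and average over the $\theta_w$.
\end{proof}

The weights in \eqref{eqn:sdpi-chi2} cannot be lowered. If every $P_w$ reveals its input with probability $\epsilon$ and erases it otherwise, then the left side is $\epsilon\sum_w\tau(o,w)^2+O(\epsilon^2)$. So Theorem~\ref{thm:sdpi} computes the $\chi^2$ multi-terminal contraction coefficient of \cite{GP23} for every ferromagnetic hyperedge, whatever its size. It is the average of $\tau(o,w)^2$ over the terminals.

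\begin{proof}[Proof of Theorem~\ref{thm:general}]
  Let $\mu$ be a limit point of the models on balls, for some field. It is a Gibbs measure. Inequality \eqref{eqn:sdpi-mi} involves finitely many spins, and finite-volume correlations are at most $\tau$. So \eqref{eqn:sdpi-mi} holds under $\mu$ for all finite disjoint $A,W$.

  Choose cutsets $\Pi_n$ with $\sum_{w\in\Pi_n}\tau(o,w)^2\to0$, and fix a finite set $A$. Since $\tau$ is positive, $\Pi_n$ eventually avoids any given ball. Thus for large $n$ the set $A$ lies in the finite component of $o$ in $G\setminus\Pi_n$. By the Markov property, $\sigma_A$ is conditionally independent of the tail $\sigma$-algebra $\mathcal T$ given $\sigma_{\Pi_n}$. Therefore
  \begin{align}
    I(\sigma_A;\mathcal T)\le I(\sigma_A;\sigma_{\Pi_n})
    \le\sum_{x\in A}\sum_{w\in\Pi_n}\tau(x,w)^2
    \le\sum_{x\in A}\frac1{\tau(o,x)^2}\sum_{w\in\Pi_n}\tau(o,w)^2,
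  \end{align}
  where the first step is by data processing, the second is by \eqref{eqn:sdpi-mi} and $\varphi(t)\le t^2$, and the third is by \eqref{eqn:griffiths}. The right side tends to zero. So $\mathcal T$ is independent of $\sigma_A$ for every finite $A$, and hence it is trivial.
\end{proof}

\section{Non-reconstruction on hyperbolic lattices} \label{sec:hyp}
From now on $G$ is a hyperbolic lattice and the field is zero. Spheres are cutsets, so our task is to make $\sum_{v\in S_r}\tau_\beta(o,v)^2$ small for some $r$.

For $\alpha\in\{1,2\}$ we consider the mass of a sphere, and the largest mass of a cone inside it:
\begin{align}
  s_r^{(\alpha)}(\beta):=\sum_{v\in S_r}\tau_\beta(o,v)^\alpha,\qquad
  c_r^{(\alpha)}(\beta):=\sup_{x\in V}\ \sum_{v\in S_r:\ (v|x)_o\ge r/4}\tau_\beta(o,v)^\alpha.
\end{align}
The case $\alpha=1$ is needed only for Theorem~\ref{thm:gap}.

\begin{proposition}[Bounded spheres and light cones] \label{prop:cones}
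  There is a constant $C$, depending only on $G$ and $\Gamma$, such that the following holds. Let $\alpha\in\{1,2\}$ and $\beta>0$, and suppose that $\sum_{v\in\Lambda_R}\tau_\beta(o,v)^\alpha=e^{o(R)}$. Then
  \begin{enumerate}[label=(\roman*)]
    \item \label{item:cones-sphere} $s_r^{(\alpha)}(\beta)\le C(\tanh\beta)^{-C}$ for all $r$;
    \item \label{item:cones-cone} $\liminf_{r\to\infty}c_r^{(\alpha)}(\beta)=0$.
  \end{enumerate}
\end{proposition}
The proof of Prop.~\ref{prop:cones} is in Section~\ref{sec:cones}.

\begin{lemma}[Small correlations are sensitive to temperature] \label{lem:strict}
  For $0<\beta<\beta_1$ and $\epsilon>0$ there is $t>0$ such that, on any graph,
  \begin{align}
    \tau_{\beta_1}(x,y)\le t\quad\Longrightarrow\quad\tau_\beta(x,y)\le\epsilon\,\tau_{\beta_1}(x,y).
  \end{align}
\end{lemma}
This is a weak form of a result of \cite{GP97}. We include a proof in Section~\ref{sec:strict}.

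\begin{proof}[Proof of Theorem~\ref{thm:hyp}\ref{item:hyp-below}]
  Pick $\beta_1\in(\beta,\beta_{\KS})$. Then $\kappa(\beta_1)=0$, so Prop.~\ref{prop:cones} applies at $\beta_1$ with $\alpha=2$. By part~\ref{item:cones-sphere}, $M:=\sup_rs_r^{(2)}(\beta_1)$ is finite. Each $v\in S_r$ belongs to its own cone, because $(v|v)_o=r$. So part~\ref{item:cones-cone} gives
  \begin{align}
    \liminf_{r\to\infty}\ \max_{v\in S_r}\tau_{\beta_1}(o,v)=0.
  \end{align}
  Given $\epsilon>0$, take $t$ from Lemma~\ref{lem:strict} and choose $r\ge1$ for which this maximum is at most $t$. Then $s_r^{(2)}(\beta)\le\epsilon^2M$. Thus \eqref{eqn:cutset} holds at $\beta$, and Theorem~\ref{thm:general} finishes the proof.
\end{proof}

\section{Discussions} \label{sec:discussion}
We have left open the case $\beta=\beta_{\KS}$. By left-continuity and Prop.~\ref{prop:cones}, the sums $s_r^{(2)}(\beta_{\KS})$ are bounded. On a regular tree they are constant, so Theorem~\ref{thm:general} does not apply, although the free measure is known to be extremal. Handling this case seems to require a quantitative form of Lemma~\ref{lem:coupling}, showing that the revealed spins strictly weaken the coupling. We also do not know whether \eqref{eqn:cutset} gives the exact threshold on every transitive graph.

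Theorem~\ref{thm:sdpi} needs both the sign and the pairwise form of the interaction. On a triangle $o,u,w$ with $J_{ou},J_{uw}>0$, one can choose $J_{ow}<0$ so that $\sigma_o$ and $\sigma_w$ are independent. They remain dependent given $\sigma_u$, so \eqref{eqn:ekps} fails.

Positive association is not enough either. Take four signs which with probability $\lambda$ all equal one uniform sign, and which otherwise are independent and uniform. This is the hyperedge of size four in \cite{GP23}, and it satisfies the FKG lattice condition. As $\lambda\to0$, the left side of \eqref{eqn:ekps} is $(2+o(1))\lambda^2$, while the right side is $(\frac32+o(1))\lambda^2$.

\appendix

\section{Spheres and cones} \label{sec:cones}
In this section we prove Prop.~\ref{prop:cones}. Constants hidden in $O(1)$ depend only on $G$ and $\Gamma$. For $g\in\Gamma$ put $T(g):=\tau_\beta(o,go)^\alpha$, and write $T(E)=\sum_{g\in E}T(g)$. By \eqref{eqn:griffiths} and invariance,
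\begin{align} \label{eqn:supermult}
  T(gh)\ge T(g)T(h),\qquad T(g^{-1})=T(g),\qquad T(g)\ge(\tanh\beta)^{2|g|}.
\end{align}

\subsection{Geometric lemmas}
For each $z\in\Gamma$ fix a geodesic from $o$ to $zo$. For an integer $0\le t\le|z|$, fix $z[t]\in\Gamma$ sending $o$ to the point of this geodesic at distance $t$ from $o$. Note that $(z[t]\,|\,z)=t$.

\begin{lemma} \label{lem:near}
  If $|a|\le t+k$ and $|a^{-1}z|\le|z|-t+k$, then $|a^{-1}z[t]|\le3k+2\delta$.
\end{lemma}
\begin{proof}
  We may assume $k\ge0$, since otherwise the hypotheses contradict the triangle inequality. We have $(a|z)\ge|z|-|a^{-1}z|\ge t-k$, so $(a|z[t])\ge t-k-\delta$ by \eqref{eqn:hyperbolic}. Hence $|a^{-1}z[t]|=|a|+t-2(a|z[t])\le3k+2\delta$.
\end{proof}

The next lemma is a variant of a standard fact (cf.~\cite{Gou14}). We need two ways of joining a given pair of elements.

\begin{lemma}[Connectors] \label{lem:connectors}
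  There are $f_1,\ldots,f_4\in\Gamma$ with the following property. For every $g,h\in\Gamma$, at least two of them can be designated as connectors for $(g,h)$, in such a way that
  \begin{enumerate}[label=(\roman*)]
    \item every connector $f$ satisfies $|gfh|\ge|g|+|h|$;
    \item any two distinct connectors $f,f'$ satisfy $|(fh)^{-1}f'h|\ge2|h|$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  A non-elementary hyperbolic group contains four elements of infinite order whose eight fixed points on the boundary are distinct \cite{GH90}. Taking large powers of them, we obtain $D\ge0$ and $f_1,\ldots,f_4$ with
  \begin{align}
    (f_i|f_j)\le D,\qquad(f_i^{-1}|f_j^{-1})\le D\quad(i\ne j),\qquad|f_i|>4D+6\delta.
  \end{align}
  Put $D_1=D+\delta$. Call $f\in\{f_1,\ldots,f_4\}$ a connector for $(g,h)$ if $(g^{-1}|f)\le D_1$ and $(f^{-1}|h)\le D_1$. By \eqref{eqn:hyperbolic}, each of the two conditions fails for at most one $f_i$. So there are at least two connectors.

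  A connector $f$ satisfies
  \begin{align} \label{eqn:fh}
    |fh|\ge|f|+|h|-2D_1,\qquad (f|fh)=|f|-(f^{-1}|h)>D_1+\delta.
  \end{align}
  Since $D_1\ge(g^{-1}|f)\ge\min\{(g^{-1}|fh),(fh|f)\}-\delta$, it follows that $(g^{-1}|fh)\le D_1+\delta$. Therefore
  \begin{align}
    |gfh|=|g|+|fh|-2(g^{-1}|fh)\ge|g|+|h|+|f|-4D_1-2\delta\ge|g|+|h|.
  \end{align}
  For distinct connectors $f,f'$, two applications of \eqref{eqn:hyperbolic} give
  \begin{align}
    D\ge(f|f')\ge\min\{(f|fh),(fh|f'h),(f'h|f')\}-2\delta.
  \end{align}
  By \eqref{eqn:fh} the first and third entries exceed $D+2\delta$. So $(fh|f'h)\le D+2\delta$, and
  \begin{align}
    |(fh)^{-1}f'h|=|fh|+|f'h|-2(fh|f'h)\ge2|h|+|f|+|f'|-6D-8\delta\ge2|h|.
  \end{align}
\end{proof}

Let $K:=\max_i|f_i|$. If $f$ is a connector for $(g,h)$ and $z=gfh$, then $|g|+|h|\le|z|\le|g|+|h|+K$ and $|g^{-1}z|\le|z|-|g|+K$. By Lemma~\ref{lem:near}, $g$ lies within distance $O(1)$ of $z[|g|]$. Balls in $\Gamma$ are finite, and $h$ is determined by $z,g,f$. We record the consequence:
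\begin{align} \label{eqn:multiplicity}
  \text{given $z$ and $r$, only $O(1)$ triples $(g,f,h)$ have $z=gfh$, $|g|=r$ and $f$ a connector for $(g,h)$.}
\end{align}

\subsection{Spheres are bounded}
\begin{proof}[Proof of Prop.~\ref{prop:cones}\ref{item:cones-sphere}]
  Fix $r$. Join every $g$ with $|g|=r$ to every $h$ with $|h|\le R$ by a connector. By \eqref{eqn:supermult} and \eqref{eqn:multiplicity},
  \begin{align}
    T(\{|z|\le R+r+K\})\ge\frac{(\tanh\beta)^{2K}}{O(1)}\;T(\{|g|=r\})\;T(\{|h|\le R\}).
  \end{align}
  If the factor multiplying $T(\{|h|\le R\})$ were larger than one, then iteration would show that $T(\{|h|\le R\})$ grows exponentially in $R$. This is excluded by the hypothesis. So $T(\{|g|=r\})\le O(1)(\tanh\beta)^{-2K}$.
\end{proof}

\subsection{Cones are light}
Suppose that every large sphere contains a heavy cone. We join the inverse of one heavy cone to another. Near the junction, the middle portion of the resulting geodesic is essentially determined, and the two connectors give two versions of it which separate at the junction. Moving the junction then produces more heavy middle portions than a sphere of bounded mass can hold.

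\begin{proof}[Proof of Prop.~\ref{prop:cones}\ref{item:cones-cone}]
  Assume the conclusion is false. Then there is $\epsilon>0$ such that for every large $r$ some $x_r\in\Gamma$ satisfies
  \begin{align}
    T(E_r)\ge\epsilon,\qquad\text{where }E_r:=\{g:|g|=r,\ (g|x_r)\ge r/4\}.
  \end{align}
  In particular $|x_r|\ge r/4$. For $g\in E_r$ and an integer $0\le t\le r/4$, \eqref{eqn:hyperbolic} gives $(g|x_r[t])\ge t-\delta$, that is,
  \begin{align} \label{eqn:prefix}
    |x_r[t]^{-1}g|\le r-t+2\delta.
  \end{align}

  \textbf{Step 1: middle portions.}
  Let $L$ be a large integer, and let $Z=\{z:20L\le|z|\le20L+K\}$. For $z\in Z$ define
  \begin{align}
    W(z):=z[9L]^{-1}z[11L],
  \end{align}
  and let $\nu(y):=T(\{z\in Z:W(z)=y\})$. By part~\ref{item:cones-sphere}, the total mass of $\nu$ is at most a constant $M$ which does not depend on $L$.

  For $j\in\{0,\ldots,2L\}$ put
  \begin{align}
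    r=9L+j,\qquad s=11L-j,\qquad a=x_r[j],\qquad b=x_s[2L-j].
  \end{align}
  Both $r/4$ and $s/4$ exceed $2L$, so \eqref{eqn:prefix} applies to $a$ and $b$. Let $g\in E_r$ and $h\in E_s$, and let $f$ be a connector for $(g^{-1},h)$. Then $z=g^{-1}fh$ belongs to $Z$, and
  \begin{align}
    |g^{-1}a|&\le9L+2\delta, & |(g^{-1}a)^{-1}z|&=|a^{-1}fh|\le11L+K\le|z|-9L+K,\\
    |g^{-1}fb|&\le11L+K, & |(g^{-1}fb)^{-1}z|&=|b^{-1}h|\le9L+2\delta\le|z|-11L+2\delta.
  \end{align}
  Let $F$ be the finite symmetric set $\{u\in\Gamma:|u|\le3K+8\delta\}$. Lemma~\ref{lem:near} shows that $z[9L]\in g^{-1}aF$ and $z[11L]\in g^{-1}fbF$. Hence
  \begin{align} \label{eqn:window}
    W(g^{-1}fh)\in F\,a^{-1}fb\,F.
  \end{align}
  The right side does not depend on $g$ or $h$.

  \textbf{Step 2: two heavy elements for each $j$.}
  There are six pairs among $f_1,\ldots,f_4$. So some pair $f\ne f'$ consists of connectors for $(g^{-1},h)$ for all $(g,h)$ in a set $\mathcal E_j\subseteq E_r\times E_s$ with
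  \begin{align}
    \sum_{(g,h)\in\mathcal E_j}T(g)T(h)\ge\epsilon^2/6.
  \end{align}
  Put $y_j=a^{-1}fb$ and $y'_j=a^{-1}f'b$. By \eqref{eqn:supermult}, \eqref{eqn:multiplicity} and \eqref{eqn:window}, there is $c>0$, independent of $j$ and $L$, such that $y_j$ and $y'_j$ both belong to
  \begin{align}
    Y:=\{y\in\Gamma:\nu(FyF)\ge c\}.
  \end{align}
  Each element of $\Gamma$ lies in $FyF$ for at most $|F|^2$ values of $y$. Therefore $|Y|\le|F|^2M/c$, a bound which does not depend on $L$.

  \textbf{Step 3: the pair $(y_j,y'_j)$ nearly determines $j$.}
  We have $y_j^{-1}y'_j=(fb)^{-1}f'b$, so $|y_j^{-1}y'_j|\le2(2L-j)+2K$. For a lower bound take any $(g,h)\in\mathcal E_j$. Then
  \begin{align}
    2s\le|(fh)^{-1}f'h|\le2|b^{-1}h|+|y_j^{-1}y'_j|\le2\big(s-(2L-j)+2\delta\big)+|y_j^{-1}y'_j|,
  \end{align}
  where the first step is by Lemma~\ref{lem:connectors}, the second is the triangle inequality, and the third is by \eqref{eqn:prefix}. Thus
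  \begin{align}
    -4\delta\le|y_j^{-1}y'_j|-2(2L-j)\le2K.
  \end{align}
  So each pair in $Y\times Y$ arises from at most $K+2\delta+1$ values of $j$. It follows that $2L+1\le(K+2\delta+1)|Y|^2$, which is false for large $L$.
\end{proof}

\section{Lowering the inverse temperature} \label{sec:strict}
\begin{proof}[Proof of Lemma~\ref{lem:strict}]
  Finite-volume correlations increase to their limits. So it is enough to treat a finite connected graph, with $t$ independent of the graph.

  Let $\bP_p$ be the random-cluster measure with cluster weight $2$ and edge parameter $p$ \cite{Gri06}. Put $p_0=1-e^{-2\beta}$, $p_1=1-e^{-2\beta_1}$, $\Delta=(p_1-p_0)/2$ and $\bar p=p_0+\Delta$. For an edge configuration $\omega$, let $N(\omega)$ be the least number of closed edges on a path from $x$ to $y$, and let $u_k(p)=\bP_p[N\le k]$. Then $\tau_\beta(x,y)=u_0(p_0)$ and $\tau_{\beta_1}(x,y)=u_0(p_1)$. Writing $|\omega|$ for the number of open edges, every event $A$ satisfies
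  \begin{align} \label{eqn:russo}
    \frac d{dp}\bP_p[A]=\frac{\Cov_p(|\omega|,\mathbf 1_A)}{p(1-p)}.
  \end{align}

  The function $|\omega|+N$ is increasing in $\omega$. By FKG, $\Cov_p(|\omega|,\mathbf 1_{N=0})\ge-\Cov_p(N,\mathbf 1_{N=0})=u_0(p)\,\bE_pN$. Hence $(\log u_0)'\ge4\bE_pN$. Since $\bE_pN$ is non-increasing in $p$,
  \begin{align} \label{eqn:steep}
    u_0(p_0)\le u_0(p_1)\exp(-4\Delta\,\bE_{\bar p}N).
  \end{align}

  It remains to show that $\bE_{\bar p}N$ is large when $u_0(p_1)$ is small. Let $A$ be increasing, and let $\omega^e$ be $\omega$ with the edge $e$ opened. The law of the other edges given $\omega_e=1$ stochastically dominates their law given $\omega_e=0$. Also $\bP_p[\omega_e=1]\ge p/2$. Therefore
  \begin{align}
    \Cov_p(\omega_e,\mathbf 1_A)\ge\frac p2\,\bP_p[\omega\notin A,\ \omega^e\in A].
  \end{align}
  Take $A=\{N\le k\}$. If $N=k+1$, then opening some edge makes $A$ occur. So \eqref{eqn:russo} gives $u_k'\ge\frac12(u_{k+1}-u_k)$. Since $u_{k+1}$ is non-decreasing, integration yields $u_k(p+\ell)\ge(1-e^{-\ell/2})\,u_{k+1}(p)$. Using this $k$ times with $\ell=\Delta/k$,
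  \begin{align}
    u_0(p_1)\ge a_k\,u_k(\bar p),\qquad a_k:=\big(1-e^{-\Delta/(2k)}\big)^k.
  \end{align}
  Choose $k\ge1$ with $e^{-2\Delta k}\le\epsilon$, and set $t=a_k/2$. If $u_0(p_1)\le t$, then $u_k(\bar p)\le\frac12$, so $\bE_{\bar p}N\ge k/2$. Now \eqref{eqn:steep} gives the claim.
\end{proof}

\section{Reconstruction above the KS threshold} \label{sec:recon}
For finitely supported $a:\Gamma\to\bR$, let $\lambda_\Gamma(a)$ be the operator of left convolution by $a$ on $\ell^2(\Gamma)$. We use the rapid decay property of hyperbolic groups. It is usually stated for word length, which is comparable to $|g|$ up to additive and multiplicative constants.

\begin{lemma}[\cite{Jol90,dlH88}] \label{lem:rd}
  There is a constant $C$ such that every $a$ supported on $\{g:|g|\le R\}$ satisfies $\|\lambda_\Gamma(a)\|\le C(1+R)^C\|a\|_2$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}\ref{item:hyp-above}]
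  Let $Q_r$ be the orthogonal projection of $L^2(\mu_\beta)$ onto the closed linear span of the spins outside $\Lambda_r$. The norms $\|Q_r\sigma_o\|$ are non-increasing in $r$. If their limit is positive, then finite linear combinations approximating $Q_r\sigma_o$ are the required estimators. In that case reconstruction is possible, because $\varphi(t)\ge t^2/2$ gives $I(\sigma_o;\sigma_{V\setminus\Lambda_r})\ge\frac12\|Q_r\sigma_o\|^2$. So it suffices to assume $\|Q_r\sigma_o\|\to0$ and to deduce that $\kappa(\beta)=0$.

  Put $\xi_r=\sigma_o-Q_r\sigma_o$, so that $\xi_r\to\sigma_o$. The function $u_r(g):=\langle\xi_r,\sigma_{go}\rangle$ vanishes for $|g|>r$, and so lies in $\ell^2(\Gamma)$. Since $\mu_\beta$ is $\Gamma$-invariant, there is a unitary representation $\pi$ on $L^2(\mu_\beta)$ with $\pi(g)\sigma_v=\sigma_{gv}$.

  Let $a$ be finitely supported with $a(g^{-1})=a(g)$, and put $\rho=\|\lambda_\Gamma(a)\|$. The operators $\pi(a)=\sum_ga(g)\pi(g)$ and $\lambda_\Gamma(a)$ are self-adjoint, with spectra in $[-\|a\|_1,\|a\|_1]$. For a real polynomial $q$, let $q(a)$ be its value at $a$ in the group algebra. Then
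  \begin{align}
    |\langle\xi_r,q(\pi(a))\sigma_o\rangle|=\Big|\sum_gq(a)(g)\,u_r(g)\Big|
    \le\|u_r\|_2\,\|q(a)\|_2\le\|u_r\|_2\max_{|t|\le\rho}|q(t)|.
  \end{align}
  The last step holds because $q(a)$ is the image of the unit mass at the identity under $q(\lambda_\Gamma(a))$. By uniform approximation, the bound between the two ends extends to all continuous $q$.

  Take $q(t)=\max\{t-\rho,0\}$. Then $\langle\xi_r,q(\pi(a))\sigma_o\rangle=0$ for every $r$, and so $\langle\sigma_o,q(\pi(a))\sigma_o\rangle=0$. Since $t\le\rho+q(t)$, we obtain
  \begin{align}
    \sum_ga(g)\,\tau_\beta(o,go)=\langle\sigma_o,\pi(a)\sigma_o\rangle\le\|\lambda_\Gamma(a)\|.
  \end{align}
  Finally choose $a(g)=\tau_\beta(o,go)\mathbf 1\{|g|\le R\}$. The left side is $\|a\|_2^2$, so Lemma~\ref{lem:rd} gives $\|a\|_2\le C(1+R)^C$. Thus $\kappa(\beta)=0$.
\end{proof}

\section{The intermediate phase} \label{sec:gap}
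We use two classical results. First, on a transitive graph, $\sum_v\tau_\beta(o,v)<\infty$ for every $\beta<\beta_c$ \cite{DCT16}. Second, define
\begin{align}
  H_\beta(x,u):=\tau_\beta^{\Lambda_r(x)}(x,u)\,\mathbf 1\{d(x,u)=r\},
\end{align}
where a superscript indicates the finite graph on which the correlation is computed. The Simon-Lieb inequality \cite{Sim80,Lie80}, combined with the Griffiths inequalities, states that for any finite $\Lambda\subseteq V$ and $d(x,y)>r$,
\begin{align} \label{eqn:simon}
  \tau_\beta^\Lambda(x,y)\le\sum_uH_\beta(x,u)\,\tau^\Lambda_\beta(u,y).
\end{align}
Here $\tau^\Lambda_\beta$ is taken to be zero outside $\Lambda\times\Lambda$.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
  Spheres in $G$ grow exponentially, so \eqref{eqn:griffiths} gives $\kappa(\beta)>0$ for large $\beta$. Hence $\beta_{\KS}<\infty$, and $\beta_c<\infty$ by the first result above. Also $\beta_c>0$, because degrees are bounded.

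  \textbf{Step 1: estimates at $\beta_c$.}
  For $\beta<\beta_c$, Prop.~\ref{prop:cones}\ref{item:cones-sphere} applies with $\alpha=1$. By left-continuity its bound persists at $\beta_c$, so $M:=\sup_rs_r^{(1)}(\beta_c)$ is finite. Then Prop.~\ref{prop:cones}\ref{item:cones-cone} applies at $\beta_c$, and $c_r:=c_r^{(1)}(\beta_c)$ satisfies $\liminf_rc_r=0$. Fix $r\ge1$ with $(M+1)c_r^{1/3}<1$.

  \textbf{Step 2: an operator bound at $\beta_c$.}
  Consider the symmetric kernel $\bar H(x,y)=\tau_{\beta_c}(x,y)\mathbf 1\{d(x,y)=r\}$. We apply the Schur test with $\psi(x)=e^{-\gamma d(o,x)}$, where $\gamma>0$ is defined by $e^{\gamma r}=c_r^{-2/3}$. For $y\in S_r(x)$,
  \begin{align}
    d(o,y)-d(o,x)=r-2(o|y)_x.
  \end{align}
  If $(o|y)_x<r/4$, then $\psi(y)/\psi(x)\le e^{-\gamma r/2}$. The remaining $y$ form a cone based at $x$. By transitivity their total $\bar H(x,\cdot)$-mass is at most $c_r$, and for them $\psi(y)/\psi(x)\le e^{\gamma r}$. Therefore
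  \begin{align}
    \sum_y\bar H(x,y)\frac{\psi(y)}{\psi(x)}\le Me^{-\gamma r/2}+c_re^{\gamma r}=(M+1)c_r^{1/3}<1.
  \end{align}
  So $\bar H$ has norm less than one on $\ell^2(V)$. Since $0\le H_{\beta_c}\le\bar H$ entrywise, $\|H_{\beta_c}\|<1$.

  \textbf{Step 3: passing beyond $\beta_c$.}
  By transitivity, the non-zero entries of $H_\beta$ are given by finitely many continuous functions of $\beta$. There are $|S_r|$ of them in each row and each column. So $\beta\mapsto H_\beta$ is continuous in operator norm, and $\|H_\beta\|<1$ for some $\beta>\beta_c$. For this $\beta$, \eqref{eqn:simon} gives
  \begin{align}
    \|\tau_\beta^\Lambda(\cdot,o)\|_2\le|\Lambda_r|^{1/2}+\|H_\beta\|\,\|\tau_\beta^\Lambda(\cdot,o)\|_2
  \end{align}
  for every finite $\Lambda$. Letting $\Lambda$ increase to $V$, we get $\sum_v\tau_\beta(o,v)^2\le|\Lambda_r|/(1-\|H_\beta\|)^2$. Hence $\kappa(\beta)=0$ and $\beta_{\KS}\ge\beta>\beta_c$. The last assertion of the theorem follows from Theorem~\ref{thm:hyp}\ref{item:hyp-below}.
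\end{proof}

\end{document}
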